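\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Proj{{\rm Proj}}
\def\supp{{\rm supp}\,}
\def\Net{{\mathcal N}}
\def\fl{{\rm fl}}
\def\spk{{\rm sp}}

\title{Every convex body has an almost unconditional section of polynomial dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a convex body in $\R^n$ with the origin in its interior, and let $\varepsilon\in(0,1/2]$. We prove that $B$ has a section through the origin, of dimension $\lfloor\frac12 n^{c\varepsilon/\log\frac1\varepsilon}\rfloor$, which admits a $(1+\varepsilon)$-unconditional basis. In particular, every $n$-dimensional normed space has a subspace of dimension a power of $n$ with a $2$-unconditional basis, and every convex body has an almost centrally symmetric section of such dimension. For normed spaces, the theorem of Alon and Milman gives dimension $\exp(c\sqrt{\log n})$, and it is known that no exponent larger than $1/2$ is possible. The basis is built from independent sparse vectors of almost maximal norm, whose distributions are made subgaussian by an exponential change of measure.
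\end{abstract}

\section{Introduction}

The {\it unconditional basic sequence problem} asked whether every infinite-dimensional Banach space contains an infinite unconditional basic sequence. W.T.~Gowers and B.~Maurey showed that the answer is negative \cite{GM}. This note deals with the finite-dimensional form of the problem: how long an unconditional sequence can be found in every $n$-dimensional normed space? In geometric terms, we look for large sections of a convex body which, in suitable coordinates, are almost invariant under reflections in the coordinate hyperplanes.

Let $B\subset\R^n$ be a convex body with the origin in its interior, and let $\|\cdot\|_B$ be its Minkowski functional. We call linearly independent vectors $y_1,\dots,y_k$ {\it $K$-unconditional} with respect to $B$ if
$$\Big\|\sum_{i=1}^k\sigma_ia_iy_i\Big\|_B\leq K\Big\|\sum_{i=1}^k a_iy_i\Big\|_B
\quad\mbox{for all }a\in\R^k,\ \sigma\in\{-1,1\}^k.$$

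An orthonormal basis of a Euclidean space is $1$-unconditional, so Dvoretzky's theorem \cite{Dvoretzky,Milman} provides such sequences with $k$ of order $\log n$. Much recent work on that theorem concerns the dependence on the precision $\varepsilon$. K.~Tikhomirov \cite{Tikhomirov} used superconcentration to find $(1+\varepsilon)$-Euclidean random sections of dimension $c\varepsilon\log n/\log\frac1\varepsilon$ in spaces with a $1$-unconditional basis. G.~Paouris and P.~Valettas \cite{PV} obtained sections of this dimension in all normed spaces, and B.~Klartag and S.~Moshe \cite{KM} recently reached dimension $c\log n/\log\frac1\varepsilon$. The cube shows that Euclidean sections cannot take us beyond the logarithmic scale.

Longer unconditional sequences were studied by D.~Amir and V.~Milman \cite{AmM1,AmM2} and by Gowers \cite{Gowers1,Gowers2}. They obtained sequences of polynomial length under additional hypotheses, such as polynomial growth of the norms of random sums. For an arbitrary space, the best published estimate we know of comes from the following result (see also \cite{Talagrand}).

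\begin{theor}[{\bf The Alon--Milman dichotomy}, \cite{AM}]\label{th:AM}
For every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that every normed space of large dimension $n$ has a subspace of dimension $k\geq\exp(c(\varepsilon)\sqrt{\log n})$ which is $(1+\varepsilon)$-isomorphic either to $\ell_2^k$ or to $\ell_\infty^k$.
\end{theor}

The space $\ell_p^n$ with $p=\sqrt{\log n}$ shows that this dichotomy cannot be improved, but that space itself has a $1$-unconditional basis. The known obstructions to unconditionality appear only in much higher dimension. T.~Figiel and W.B.~Johnson \cite{FJ} found spaces whose large subspaces all have large Gordon--Lewis constants. The saturation theorem of S.~Szarek and N.~Tomczak-Jaegermann \cite{ST} gives, for each $K$, $n$-dimensional spaces with no $K$-unconditional sequence longer than $C(K)\sqrt{n\log n}$. This leaves the question whether the true length is a power of $n$. We show that it is.

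\begin{theor}[{\bf Unconditional sections of polynomial dimension}]\label{th:main}
There is a universal constant $C>0$ with the following property. Let $k\in\N$, $\varepsilon\in(0,1/2]$ and
$$n\geq(2k)^{C\varepsilon^{-1}\log\frac1\varepsilon}.$$
Then for every convex body $B\subset\R^n$ with the origin in its interior there are $k$ vectors which are $(1+\varepsilon)$-unconditional with respect to $B$.
\end{theor}

The body is not assumed to be symmetric. Taking all the signs equal to $-1$, and applying the theorem to the polar body as well, we obtain

\begin{cor}
Let $k,\varepsilon,n$ be as in Theorem~\ref{th:main}. Then every $n$-dimensional normed space has a $k$-dimensional subspace and a $k$-dimensional quotient with $(1+\varepsilon)$-unconditional bases. Every convex body in $\R^n$ with the origin in its interior has a $k$-dimensional section $L$ with $-L\subset(1+\varepsilon)L$, and a $k$-dimensional projection with the same property.
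\end{cor}

Here too the exponent cannot exceed $1/2$: E.~Gluskin, A.~Litvak and N.~Tomczak-Jaegermann \cite{GLT} constructed convex bodies whose projections of rank much larger than $\sqrt{n\log n}$ are all far from symmetric.

\bigskip

As in \cite{AM,Talagrand}, the proof starts with two alternatives. If the Gaussian mean of the norm in John's position is at least a small power of $n$, then the body has a Euclidean section of polynomial dimension. Otherwise we can pass to a subspace which resembles $\ell_\infty^N$ up to a small power of $N$. Call a norm $\|\cdot\|$ on $\R^N$ {\it $M$-cubical} if
$$\|e_i\|\geq1\ \mbox{ for all }i\leq N,\qquad \|x\|\leq M\|x\|_\infty\ \mbox{ for all }x\in\R^N.$$
The classical way to remove the factor $M$ is the blocking procedure of R.C.~James \cite{James}. It raises the dimension to a power of order $1/\log M$, and this is the source of the square root in Theorem~\ref{th:AM}. The core of this note is that unconditionality can be reached at a cost which is only polynomial in $M$.

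\begin{theor}\label{th:core}
There is a universal constant $C>0$ with the following property. Let $m\in\N$, $M\geq2$, $N\geq Cm^{10}M^{18}$, and let $\|\cdot\|$ be an $M$-cubical norm on $\R^N$. Then there are $200$-unconditional vectors $z_1,\dots,z_m$ such that
$$\|a\|_\infty\leq\Big\|\sum_{j=1}^m a_jz_j\Big\|\leq48M\|a\|_\infty,\qquad a\in\R^m.$$
\end{theor}

Here is the idea. Let $\Gamma$ be the largest norm of a sparse vector with coordinates in $\{-1,0,1\}$. Borrowing the terminology of \cite{Tikhomirov}, we split each functional into a spiky part and a flat part. The spiky part has $\ell_1$-norm at most $\Gamma$, so it does no harm if the $z_j$ are almost disjoint and have norms comparable to $\Gamma$. The flat part has small Euclidean norm, so it does no harm if the $z_j$ are independent and subgaussian. The difficulty is to meet both requirements, because a vector with independent random signs can have norm far below $\Gamma$.

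We show that, after some coordinates are deleted, vectors of norm at least $\Gamma/2$ survive a random thinning of the rest. This yields a well-spread distribution on such vectors. An exponential tilt then makes the distribution subgaussian around its mean. Most of the mean can be subtracted without reducing the norm much, and what is left of it is too sparse to affect the flat parts. Spread distributions are familiar from work on sunflowers \cite{ALWZ}, and the tilting step is an elementary relative of the decompositions of measures due to T.~Austin \cite{Austin} and R.~Eldan \cite{Eldan}. No results from these three papers are needed.

\section{Notation and preliminaries}

We write $[N]=\{1,\dots,N\}$ and denote by $x(i)$ the $i$-th coordinate of a vector $x$. For $U\subset[N]$, the space of vectors supported on $U$ is $\R^U$, and $\Proj_U$ is the coordinate projection onto it. An {\it $s$-sparse sign vector} has coordinates in $\{-1,0,1\}$, at most $s$ of them non-zero. The standard Gaussian vector is denoted by $G$. The letters $c,C,C_1,\dots$ stand for positive universal constants.

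If $B$ is a convex body with the origin in its interior and $B^\circ$ is its polar, then $\|x\|_B=\max_{f\in B^\circ}\langle f,x\rangle$. The {\it symmetrization} of $\|\cdot\|_B$ is the norm
$$\|x\|:=\max(\|x\|_B,\|-x\|_B)=\max_{f\in B^\circ}|\langle f,x\rangle|.$$
We have $\big|\|x\|_B-\|y\|_B\big|\leq\|x-y\|$, and for every symmetrically distributed random vector $X$,
\begin{equation}\label{eq:sym}
\Exp\|X\|_B\geq\tfrac12\,\Exp\|X\|.
\end{equation}

For $k,M\in\N$ we use the grid $\Net_{k,M}:=(M^{-1}{\mathbb Z}\cap[-1,1])^k$, which has $(2M+1)^k$ points. For every $a\in[-1,1]^k$ there is $\bar a\in\Net_{k,M}$ with $\|a-\bar a\|_\infty\leq1/M$ and $\supp\bar a\subset\supp a$.

\subsection{Concentration inequalities}

The following form of the Dvoretzky--Milman theorem does not require symmetry.

\begin{theor}[{\cite{Milman,Gordon}; see \cite[Section~11.3]{Vershynin}}]\label{th:DM}
Let $B\subset\R^n$ be a convex body containing the unit Euclidean ball, let $\varepsilon\in(0,1/2]$, and let $k\leq c\varepsilon^2(\Exp\|G\|_B)^2$. Then there are $y_1,\dots,y_k\in\R^n$ such that $\|a\|_2\leq\|\sum_ia_iy_i\|_B\leq(1+\varepsilon)\|a\|_2$ for all $a\in\R^k$.
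\end{theor}

\begin{theor}[{Talagrand's inequality; see \cite[Chapter~4]{Ledoux}}]\label{th:tal}
Let $\xi$ be uniformly distributed on $\{-1,1\}^N$, and let $h:\R^N\to\R$ be convex and $L$-Lipschitz with respect to the Euclidean norm. Then
$$\Prob\big\{|h(\xi)-\Exp h(\xi)|>t\big\}\leq C\exp(-ct^2/L^2),\qquad t>0.$$
\end{theor}

\subsection{John's position}

A symmetric convex body is in John's position if its inscribed ellipsoid of maximal volume is the unit Euclidean ball. The next lemma is essentially due to M.~Talagrand \cite{Talagrand}.

\begin{lemma}\label{l:john}
Let $n\geq256$ and $M\geq32$. Let $\|\cdot\|$ be a norm on $\R^n$ whose unit ball is in John's position, and assume that $\Exp\|G\|\leq M/32$. Then there are $N\geq\sqrt n/4$ linearly independent vectors $x_1,\dots,x_N$ such that the norm $a\mapsto\|\sum_ia_ix_i\|$ is $M$-cubical.
\end{lemma}
\begin{proof}
By the Dvoretzky--Rogers lemma (see \cite{AGM}), there are orthonormal vectors $u_i$, $i\leq\lceil n/2\rceil$, with $\|u_i\|\geq1/2$. Below, $f$ runs over the dual unit ball. Since $\|f\|_2\leq1$, we have $\sum_i|\langle f,u_i\rangle|\leq\sqrt n$.

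Let $I$ contain each index independently with probability $n^{-1/2}$, and let $\xi_i$ be independent random signs. Symmetrization, the contraction principle and the comparison of signs with Gaussian variables \cite[Chapters~4 and~6]{LT} give
$$\Exp\max_f\sum_{i\in I}|\langle f,u_i\rangle|
\leq1+2\,\Exp\max_f\sum_{i\in I}\xi_i|\langle f,u_i\rangle|
\leq1+2\,\Exp\Big\|\sum_i\xi_iu_i\Big\|\leq1+3\,\Exp\|G\|.$$
So with probability at least $3/4$ the maximum on the left is at most $4+12\,\Exp\|G\|\leq M/2$. By Chebyshev's inequality, $|I|\geq\sqrt n/4$ with probability at least $1/2$. Fix a set $I$ with both properties, and take the vectors $2u_i$, $i\in I$.
\end{proof}

\subsection{Flat and spiky parts of a functional}

Let $\|\cdot\|$ be an $M$-cubical norm on $\R^N$ with dual unit ball $F$. Then $\|f\|_1\leq M$ for all $f\in F$. For $U\subset[N]$ and $s\in\N$, set
$$\omega_s(U):=\max\big\{\|x\|:\,x\in\R^U,\ \|x\|_\infty\leq1,\ \|x\|_1\leq s\big\}
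=\max_{f\in F}\ \max_{A\subset U,\,|A|\leq s}\ \sum_{i\in A}|f(i)|.$$
The first maximum is attained at an $s$-sparse sign vector. The quantity $\omega_s(U)$ is non-decreasing in $s$ and in $U$, and $1\leq\omega_s(U)\leq M$ whenever $U$ is non-empty.

\begin{lemma}\label{l:split}
Let $\Gamma\geq\max(1,\omega_s(U))$. For every $f\in F$ we can write $\Proj_Uf=f^\spk+f^\fl$, where
$$\|f^\spk\|_1\leq\Gamma,\qquad\|f^\fl\|_\infty\leq\frac{\Gamma}{s},\qquad\|f^\fl\|_2^2\leq\frac{M\Gamma^2}{s}.$$
\end{lemma}
\begin{proof}
Let $f^\spk$ consist of the $s$ coordinates of $\Proj_Uf$ which are largest in absolute value, with ties broken by the index. The first two estimates follow from the definition of $\omega_s(U)$. Finally, $\|f^\fl\|_2^2\leq\|f\|_1\|f^\fl\|_\infty\leq M\Gamma/s\leq M\Gamma^2/s$.
\end{proof}

\section{Sparse vectors of almost maximal norm}

In this section $\|\cdot\|$ is an $M$-cubical norm on $\R^N$, where $M=2^L$ for some $L\in\N$. Given $U\subset[N]$, we denote by $W_U$ the random subset which contains each element of $U$ independently with probability $1/16$.

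We first find a set of coordinates on which the largest norm of a sparse vector is stable under three operations: random thinning, reduction of the sparsity by a constant factor, and deletion of a small set.

\begin{lemma}[A stable set of coordinates]\label{l:stable}
Let $s_*\geq1$ and $\Delta\geq2$ be integers, and let $N\geq64M^6\Delta$. Then there are a non-empty set $U\subset[N]$ and an integer $s\in[s_*,M^4s_*]$ such that, with $\Gamma:=\omega_{16s}(U)$,
\begin{equation}\label{eq:stable}
\Prob\big\{\omega_s(W_U\setminus D)\geq\Gamma/2\big\}\geq\frac12
\quad\mbox{for every }D\subset[N]\mbox{ with }|D|\leq\Delta.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that no such pair $(U,s)$ exists. Put $s_t:=16^{L+1-t}s_*$. We construct sets $U_0,\dots,U_{L+1}$ with
$$|U_t|\geq64^{-t}N,\qquad\omega_{s_t}(U_t)\leq2^{-t}M.$$
Take $U_0:=[N]$. Assume that $U_t$ has been constructed and $t\leq L$. Then $|U_t|\geq N/M^6\geq64\Delta$ and $s_{t+1}\in[s_*,M^4s_*]$. Since \eqref{eq:stable} fails for the pair $(U_t,s_{t+1})$, there is a set $D$ with $|D|\leq\Delta$ such that
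$$\omega_{s_{t+1}}(W_{U_t}\setminus D)<\tfrac12\,\omega_{s_t}(U_t)$$
with probability greater than $1/2$. As $\Exp|W_{U_t}|=|U_t|/16\geq8$, Chebyshev's inequality gives $|W_{U_t}|\geq|U_t|/32$ with probability at least $1/2$. Choose a realization $W$ for which both events hold, and set $U_{t+1}:=W\setminus D$. Then $|U_{t+1}|\geq|U_t|/32-\Delta\geq|U_t|/64$, which completes the inductive step.

The set $U_{L+1}$ is non-empty and $\omega_{s_*}(U_{L+1})\leq1/2$. This contradicts the assumption $\|e_i\|\geq1$.
\end{proof}

The next lemma does not involve the norm.

\begin{lemma}[A subgaussian change of measure]\label{l:tilt}
Let $y$ be a random $s$-sparse sign vector in $\R^N$ and let $\lambda>0$. Then there is a random vector $Y$ such that
\begin{equation}\label{eq:density}
\Prob\{Y=x\}\leq e^{2\lambda s}\,\Prob\{y=x\}\quad\mbox{for all }x\in\R^N,
\end{equation}
and, for all $h\in\R^N\setminus\{0\}$ and $t>0$,
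\begin{equation}\label{eq:subg}
\Prob\big\{|\langle h,Y-\Exp Y\rangle|>t\big\}\leq2\exp\big(-\lambda t^2/\|h\|_2^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Lambda(\theta):=\log\Exp\, e^{\langle\theta,y\rangle}$. Since $\Lambda(\theta)\leq\sqrt s\,\|\theta\|_2$, the function $\Lambda(\theta)-\|\theta\|_2^2/(4\lambda)$ attains its global maximum on $\R^N$. Fix a maximizer $\theta$, and define the law of $Y$ by
$$\Prob\{Y=x\}:=e^{\langle\theta,x\rangle-\Lambda(\theta)}\,\Prob\{y=x\}.$$
At the maximizer, $\Exp Y=\nabla\Lambda(\theta)=\theta/(2\lambda)$, so $\|\theta\|_\infty\leq2\lambda$. Comparison with the origin shows that $\Lambda(\theta)\geq0$. These two facts give \eqref{eq:density}.

Comparison with the point $\theta+h$ gives
$$\log\Exp\, e^{\langle h,Y\rangle}=\Lambda(\theta+h)-\Lambda(\theta)
\leq\frac{\|\theta+h\|_2^2-\|\theta\|_2^2}{4\lambda}=\langle h,\Exp Y\rangle+\frac{\|h\|_2^2}{4\lambda}$$
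for every $h\in\R^N$. Now \eqref{eq:subg} follows from the exponential Markov inequality.
\end{proof}

Combining the two lemmas, we obtain the random vectors from which the unconditional sequence will be made.

\begin{prop}\label{p:atom}
Let $U,s,\Gamma,\Delta$ be as in Lemma~\ref{l:stable}, let $|D|\leq\Delta$, and let $\lambda\geq1/s$. Then there are a random $s$-sparse sign vector $Y$ in $\R^{U\setminus D}$ satisfying \eqref{eq:subg}, and a non-random set $T\subset U$ with $|T|\leq48\lambda s$, such that the vector
$$Z:=Y-\Exp Y+\Proj_T\,\Exp Y$$
satisfies $\|Z\|\geq\Gamma/4$ with probability one.
\end{prop}
\begin{proof}
Condition $W_U$ on the event in \eqref{eq:stable}. For each of its realizations choose an $s$-sparse sign vector $y$, supported on $W_U\setminus D$, with $\|y\|\geq\Gamma/2$. Let $Y$ be obtained from $y$ by Lemma~\ref{l:tilt}. By \eqref{eq:density}, every value of $Y$ is a value of $y$. In particular, $\|Y\|\geq\Gamma/2$.

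Let $T:=\{i:\,|\Exp Y(i)|>1/4\}$. Then $\Exp|T\cap\supp Y|\geq|T|/4$. We apply Jensen's inequality, then \eqref{eq:density}, and then the fact that the event in \eqref{eq:stable} has probability at least $1/2$:
$$2^{|T|/4}\leq\Exp\,2^{|T\cap\supp Y|}\leq e^{2\lambda s}\,\Exp\,2^{|T\cap\supp y|}
\leq2e^{2\lambda s}\,\Exp\,2^{|T\cap W_U|}=2e^{2\lambda s}\Big(\frac{17}{16}\Big)^{|T|}.$$
Since $\frac14\log2-\log\frac{17}{16}>\frac1{16}$, it follows that $|T|\leq16(2\lambda s+\log2)\leq48\lambda s$.

The vector $w:=\Exp Y-\Proj_T\Exp Y$ lies in $\R^U$, and it satisfies $\|4w\|_\infty\leq1$ and $\|4w\|_1\leq4s$. Hence $\|w\|\leq\frac14\omega_{16s}(U)=\Gamma/4$, and $\|Z\|=\|Y-w\|\geq\Gamma/4$.
\end{proof}

\section{Construction of an unconditional sequence}

In this section we prove Theorem~\ref{th:core}. Rounding $M$ up, we may assume that it is a power of two, provided that we prove the upper estimate with $24M$ in place of $48M$. Set
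$$k:=128m,\qquad\lambda:=\frac1{49k},\qquad s_*:=5\cdot49^3k^4M^2,\qquad\Delta:=4k^2M^8s_*^2.$$
The number $64M^6\Delta$ is a universal multiple of $m^{10}M^{18}$, so Lemma~\ref{l:stable} applies when the constant in the theorem is large enough. Fix the resulting $U$, $s$ and $\Gamma\geq1$. Note that $\lambda\geq1/s$ and $\omega_s(U)\leq\Gamma$.

We define the distributions of random vectors $Y_1,\dots,Y_k$ one after another. Write $p_l(i):=\Prob\{Y_l(i)\neq0\}$, so that $\sum_ip_l(i)\leq s$. Once the first $j-1$ distributions are defined, put
$$D_j:=\Big\{i:\,\sum_{l<j}p_l(i)>\frac1{4ks}\Big\}.$$
Then $|D_j|\leq4k^2s^2\leq\Delta$. Let $Y_j$, $T_j$ and $Z_j$ be given by Proposition~\ref{p:atom} with $D=D_j$. The sets $D_j$ are not random, so we can and do take $Y_1,\dots,Y_k$ to be {\it independent}.

For every $a\in\Net_{k,M}$ choose a random functional $f_a$ in the dual unit ball such that
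$$\Big\langle f_a,\sum_ja_jZ_j\Big\rangle=\Big\|\sum_ja_jZ_j\Big\|,$$
and such that $f_a$ {\it is a function of the vectors $Y_j$, $j\in\supp a$, alone}. Write $\Proj_Uf_a=f_a^\spk+f_a^\fl$ as in Lemma~\ref{l:split}. The next two lemmas control the action of these parts on the remaining vectors $Z_j$.

\begin{lemma}[The spiky part]\label{l:spiky}
With probability at least $3/4$ we have $\sum_{j=1}^k|Z_j(i)|\leq3$ for all $i$. On this event, $\sum_{j=1}^k|\langle f_a^\spk,Z_j\rangle|\leq3\Gamma$ for all $a\in\Net_{k,M}$.
\end{lemma}
\begin{proof}
If $p_j(i)>0$, then $i\notin D_j$. By independence, the probability that two of the vectors $Y_j$ have intersecting supports is therefore at most
$$\sum_{j=1}^k\sum_ip_j(i)\sum_{l<j}p_l(i)\leq ks\cdot\frac1{4ks}=\frac14.$$
For a fixed $i$, considering the last index $j$ with $p_j(i)>0$ shows that $\sum_lp_l(i)\leq\frac1{4ks}+1\leq2$. Since $|Z_j(i)|\leq|Y_j(i)|+p_j(i)$, the first assertion follows. The second one holds because $\|f_a^\spk\|_1\leq\Gamma$.
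\end{proof}

\begin{lemma}[The flat part]\label{l:flat}
With probability at least $3/4$ we have $|\langle f_a^\fl,Z_j\rangle|\leq\Gamma/k$ for all $a\in\Net_{k,M}$ and all $j\notin\supp a$.
\end{lemma}
\begin{proof}
Fix $a$ and $j\notin\supp a$. The vector $f_a^\fl$ is independent of $Y_j$, and $\|f_a^\fl\|_2^2\leq M\Gamma^2/s$. By \eqref{eq:subg},
$$\Prob\big\{|\langle f_a^\fl,Y_j-\Exp Y_j\rangle|>\lambda\Gamma\big\}\leq2\exp(-\lambda^3s/M)\leq2e^{-5kM}.$$
There are at most $k(2M+1)^k\leq\frac12e^{3kM}$ pairs $(a,j)$. So with probability at least $1-e^{-2kM}\geq3/4$ none of these events occurs. Moreover, we always have
$$|\langle f_a^\fl,\Proj_{T_j}\Exp Y_j\rangle|\leq|T_j|\,\|f_a^\fl\|_\infty\leq48\lambda\Gamma.$$
Adding the two estimates gives $|\langle f_a^\fl,Z_j\rangle|\leq49\lambda\Gamma=\Gamma/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:core}]
Fix a realization for which the conclusions of both lemmas hold, and write $v(a):=\sum_ja_jZ_j$. By Lemma~\ref{l:spiky}, $\|v(a)\|_\infty\leq3\|a\|_\infty$, and so
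\begin{equation}\label{eq:upper}
\|v(a)\|\leq3M\|a\|_\infty,\qquad a\in\R^k.
\end{equation}
All the $Z_j$ lie in $\R^U$. Hence the two lemmas together give
\begin{equation}\label{eq:key}
\sum_{j\notin\supp a}|\langle f_a,Z_j\rangle|\leq4\Gamma,\qquad a\in\Net_{k,M}.
\end{equation}

We first pass to a subsequence with a lower estimate, by the usual random selection. The functionals $g_j:=f_{e_j}$ satisfy $\langle g_j,Z_j\rangle\geq\Gamma/4$ and $\sum_{l\neq j}|\langle g_j,Z_l\rangle|\leq4\Gamma$. Let $J_0$ contain each element of $[k]$ independently with probability $1/64$, and set
$$J:=\Big\{j\in J_0:\,\sum_{l\in J_0\setminus\{j\}}|\langle g_j,Z_l\rangle|\leq\frac\Gamma8\Big\}.$$
By Markov's inequality, $\Prob\{j\in J\,|\,j\in J_0\}\geq1/2$. Thus we can fix $J_0$ so that $|J|\geq k/128=m$. Applying $g_j$ with an index $j$ for which $|a_j|$ is largest, we get
\begin{equation}\label{eq:lower}
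\|v(a)\|\geq\frac\Gamma8\,\|a\|_\infty,\qquad a\in\R^J.
\end{equation}

Now let $a\in\R^J$ with $\|a\|_\infty=1$, let $A\subset J$, and put $b:=\Proj_Aa$. Choose $\bar b\in\Net_{k,M}$ with $\supp\bar b\subset A$ and $\|b-\bar b\|_\infty\leq1/M$. By \eqref{eq:upper}, $\|v(b)-v(\bar b)\|\leq3\leq3\Gamma$. The vector $a-b$ is supported outside $\supp\bar b$, so \eqref{eq:key} yields $|\langle f_{\bar b},v(a-b)\rangle|\leq4\Gamma$. Therefore
\begin{align*}
\|v(b)\|&\leq\langle f_{\bar b},v(\bar b)\rangle+3\Gamma\leq\langle f_{\bar b},v(b)\rangle+6\Gamma\\
&\leq\langle f_{\bar b},v(a)\rangle+10\Gamma\leq\|v(a)\|+10\Gamma\leq81\|v(a)\|,
\end{align*}
where the last inequality is \eqref{eq:lower}. Changing the signs of the coefficients in $A$ turns $v(a)$ into $v(a)-2v(b)$, whose norm is at most $163\|v(a)\|$. Hence the vectors $Z_j$, $j\in J$, are $163$-unconditional. By \eqref{eq:upper} and \eqref{eq:lower}, any $m$ of the vectors $8Z_j/\Gamma$, $j\in J$, have the required properties.
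\end{proof}

\section{The almost isometric theorem}

It remains to improve the constant $200$ to $1+\varepsilon$ and to remove the symmetry assumption. Once an unconditional basis is available, changing the signs of a sparse vector changes its norm only by a constant factor. We can therefore use blocks with independent random signs, as in \cite{AmM1,Gowers1}. Throughout this section, $\|\cdot\|$ is the symmetrization of $\|\cdot\|_B$.

\begin{prop}\label{p:dichotomy}
Let $r\geq1$ and $M\geq2$ be integers, let $\varepsilon\in(0,1/2]$, and let $m\geq Cr^3M^3$. Let $B\subset\R^m$ be a convex body with the origin in its interior. Assume that the norm $\|\cdot\|$ is $M$-cubical and that the standard basis is $200$-unconditional for this norm. Then at least one of the following holds.
\begin{itemize}
\item[(a)] There are $r$ vectors which are $(1+\varepsilon)$-unconditional with respect to $B$.
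\item[(b)] There are vectors $u_1,\dots,u_r$ with $\|u_l\|\geq1$ and $\|\sum_la_lu_l\|\leq12000\,\varepsilon^{-1}\|a\|_\infty$ for all $a\in\R^r$.
\end{itemize}
\end{prop}
\begin{proof}
Let $s:=C_1rM^2$, where $C_1$ is a large integer constant. We choose $r^2M$ disjointly supported $s$-sparse sign vectors one after another, each having the largest norm among those supported on the coordinates not yet used. This is possible when $m\geq sr^2M$. The norms form a non-increasing sequence in $[1,M]$, and this interval is covered by at most $M$ dyadic intervals. So there are $r^2$ consecutive vectors with norms in $[\Gamma/2,\Gamma]$, where $\Gamma\geq1$ is the norm of the first of them. If $U$ is the union of their supports, then $\omega_s(U)\leq\Gamma$ by the choice of that first vector.

Divide these vectors into $r$ groups of size $r$, and let $U_i$ be the union of the supports in the $i$-th group. Put $A:=6000/\varepsilon$. If for some $i$ every $x\in\R^{U_i}$ satisfies $\|x\|\leq A\Gamma\|x\|_\infty$, then the vectors of the $i$-th group, multiplied by $2/\Gamma$, satisfy (b). So assume that for each $i\leq r$ there is $x_i\in\R^{U_i}$ with $\|x_i\|_\infty\leq1$ and $\|x_i\|>A\Gamma$.

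Let $\xi\in\R^U$ have independent random signs as its coordinates, and define
$$v_\xi(a):=\sum_{i=1}^ra_i\Proj_{U_i}\xi,\qquad\Psi(a):=\Exp\|v_\xi(a)\|_B,\qquad a\in\R^r.$$
The function $\Psi$ is invariant under changes of signs of the $a_i$. If $|a_i|=\|a\|_\infty$, then $\|a\|_\infty x_i$ is obtained from $v_\xi(a)$ by multiplying the coordinates by numbers in $[-1,1]$. By unconditionality and convexity, $\|v_\xi(a)\|\geq A\Gamma\|a\|_\infty/200$. Together with \eqref{eq:sym}, this gives
\begin{equation}\label{eq:psi}
\Psi(a)\geq\frac{15\,\Gamma}{\varepsilon}\,\|a\|_\infty.
\end{equation}

Apply Lemma~\ref{l:split} to the functionals $f\in B^\circ$, and set $h(x):=\sup_{f\in B^\circ}\langle f^\fl,x\rangle$ for $x\in\R^U$. Then $\big|h(x)-\|x\|_B\big|\leq\Gamma\|x\|_\infty$. For $\|a\|_\infty\leq1$, the function $\xi\mapsto h(v_\xi(a))$ is convex on $\R^U$, with Lipschitz constant at most $\Gamma\sqrt{M/s}$. By Theorem~\ref{th:tal}, it differs from its mean by more than $\Gamma$ with probability at most $C\exp(-cC_1rM)$. If $C_1$ is large enough, the union bound over the $(2M+1)^r$ points of the grid gives a realization $\xi$ with
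$$\big|\|v_\xi(a)\|_B-\Psi(a)\big|\leq3\Gamma,\qquad a\in\Net_{r,M}.$$
Both terms on the left are $M$-Lipschitz functions of $a$ with respect to $\|\cdot\|_\infty$. Hence the difference is at most $3\Gamma+2\leq5\Gamma$ on all of $[-1,1]^r$. By homogeneity and \eqref{eq:psi},
$$\big|\|v_\xi(a)\|_B-\Psi(a)\big|\leq5\Gamma\|a\|_\infty\leq\frac\varepsilon3\,\Psi(a),\qquad a\in\R^r.$$
Since $(1+\varepsilon/3)/(1-\varepsilon/3)\leq1+\varepsilon$, the vectors $\Proj_{U_i}\xi$ satisfy (a).
\end{proof}

In case (b) the distortion no longer depends on the dimension, so the argument of James \cite{James} costs only a fixed power. We include it because $B$ need not be symmetric.

\begin{lemma}\label{l:james}
Let $k,t\in\N$, $\delta\in(0,1)$ and $r=(2k)^t$. Assume that $u_1,\dots,u_r$ satisfy $\|u_l\|\geq1$ and $\|\sum_la_lu_l\|\leq(1+\delta)^t\|a\|_\infty$ for all $a\in\R^r$. Then there are vectors $w_1,\dots,w_k$ and a number $\rho>0$ such that
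$$(1-\delta)\rho\|a\|_\infty\leq\Big\|\sum_{i=1}^ka_iw_i\Big\|_B\leq(1+\delta)\rho\|a\|_\infty,\qquad a\in\R^k.$$
\end{lemma}
\begin{proof}
Suppose that $0\leq j<t$ and that we have $(2k)^{t-j}$ signed sums of the $u_l$, over disjoint sets of indices, each of norm at least $(1+\delta)^j$. This is true for $j=0$. Divide these sums into groups of size $2k$. If every group has a signed sum of norm greater than $(1+\delta)^{j+1}$, use those sums for the next step.

The procedure cannot reach $j=t$, since it would produce a signed sum of the $u_l$ of norm greater than $(1+\delta)^t$. So at some step there is a group $v_1,\dots,v_{2k}$ such that, with $\rho:=(1+\delta)^j$,
$$\|v_l\|\geq\rho\ \mbox{ for all }l,\qquad\sum_l|\langle f,v_l\rangle|\leq(1+\delta)\rho\ \mbox{ for all }f\in B^\circ.$$
After changing the signs of some $v_l$, we find $f_l\in B^\circ$ with $\langle f_l,v_l\rangle\geq\rho$. Then $\sum_{l'\neq l}|\langle f_l,v_{l'}\rangle|\leq\delta\rho$.

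Put $w_i:=v_{2i-1}-v_{2i}$. The upper estimate is immediate. In the expansion of $\sum_ia_iw_i$ in terms of the $v_l$, some $v_l$ has coefficient $+\|a\|_\infty$. Applying the corresponding $f_l$ gives the lower estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $\delta:=\varepsilon/3$, and let $t$ be the least integer with $(1+\delta)^t\geq12000/\varepsilon$. Then $t\leq C\varepsilon^{-1}\log\frac1\varepsilon$. Set
$$r:=(2k)^t,\qquad M:=C_2r,$$
where $C_2\geq32$ is a large integer constant. Note that $r\geq2^tk\geq k/\varepsilon$. If the constant in the theorem is large enough, then $n\geq C_3r^{156}$, where $C_3$ is as large a universal constant as we need. After a linear transformation, we may assume that $B\cap(-B)$ is in John's position. There are two cases.

\begin{itemize}
\item Suppose that $\Exp\|G\|>M/32$. By \eqref{eq:sym}, $\Exp\|G\|_B\geq M/64\geq C_2k/(64\varepsilon)$. When $C_2$ is large enough, Theorem~\ref{th:DM} applies, and the $k$ vectors it provides are $(1+\varepsilon)$-unconditional.

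\item Suppose that $\Exp\|G\|\leq M/32$. By Lemma~\ref{l:john}, the norm $\|\cdot\|$ is $M$-cubical in suitable coordinates on a subspace of dimension $N\geq\sqrt n/4$. Let $m:=\lceil Cr^3(48M)^3\rceil$, with $C$ taken from Proposition~\ref{p:dichotomy}. Then $m^{10}M^{18}$ is at most a universal multiple of $r^{78}$, so Theorem~\ref{th:core} applies and gives vectors $z_1,\dots,z_m$.

In the coordinates defined by these vectors, the section of $B$ by their span satisfies the assumptions of Proposition~\ref{p:dichotomy}, with $48M$ in place of $M$. In case (a) we are done, since $r\geq k$. In case (b), Lemma~\ref{l:james} gives $k$ vectors whose unconditionality constant with respect to $B$ is at most $(1+\delta)/(1-\delta)\leq1+\varepsilon$.
\end{itemize}
\end{proof}

\section{Remarks and open questions}

\begin{itemize}

\item We have not determined the optimal exponent. Combining Theorem~\ref{th:DM}, Lemma~\ref{l:john} and Theorem~\ref{th:core} with $m=M^2$ shows that every $n$-dimensional normed space contains a $200$-unconditional sequence of length at least $cn^{1/38}$. Some steps of the proof are visibly wasteful, but we do not know whether the exponent $1/2$ allowed by \cite{ST} can be approached.

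\item The factor $\varepsilon/\log\frac1\varepsilon$ in the exponent of Theorem~\ref{th:main} enters only through Lemma~\ref{l:james}. Is there a universal $c>0$ such that, for each fixed $\varepsilon$ and all large $n$, one can find $(1+\varepsilon)$-unconditional sequences of length $n^c$? In the opposite regime, where $k$ is fixed and $\varepsilon\to0$, the theorem of \cite{KM} gives a better bound than ours, and even produces Euclidean sections.

\end{itemize}

\end{document}
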